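\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{corA}{Corollary \ref{orbits}}
\newtheorem*{thmB}{Theorem \ref{large}}
\newtheorem*{thmC}{Theorem \ref{kodaira}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\K}{\mathscr K}
\newcommand{\G}{\mathscr G}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Supports of rationally equivalent zero-cycles]{On the supports of rationally equivalent zero-cycles on very general abelian varieties}
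\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martin proved that orbits for rational equivalence of degree at most $g/2+1$ on a very general abelian variety of dimension $g\geq4$ are countable. We extend this to supports of every dimension: effective zero-cycles with few points that are equivalent to cycles on a fixed subvariety of dimension less than $e$ sweep out a set of dimension less than $e$. For $e\leq g/2$ one may allow $(g-2e)^2/4-e$ points, and $(\frac12-o(1))g^2$ points if $e=o(g)$, with arbitrary multiplicities. For $e>g/2$ the threshold drops to $g-e+O(\sqrt g)$. The case $e=1$ proves a conjecture of Martin. We also compute the Kodaira dimension of every subvariety of the $k$-th symmetric power, for $k$ up to about $g^2/4$.
\end{abstract}

\maketitle

\section{Introduction}

The work of Mumford \cite{Mu} and Ro\u{\i}tman \cite{R} shows that holomorphic forms obstruct rational equivalence of zero-cycles in two ways. First, they bound the dimension of the \emph{orbits of degree $k$} of a smooth projective variety, which are the fibers of the map from its $k$-th symmetric power to $CH_0$. Second, a nonzero $e$-form prevents $CH_0$ from being supported on a subvariety of dimension less than $e$. Special families of cycles can escape both obstructions, and it is much harder to control all families at once.

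On a very general abelian variety this has been studied for orbits. Let $\G(k)$ be the least $g$ such that very general abelian varieties of dimension at least $g$ have only countable orbits of degree $k$. Such varieties contain no curve of gonality at most $k$. Pirola \cite{P} proved $\G(2)\leq3$, and Alzati and Pirola \cite{AP} proved $\G(3)\leq4$. Voisin \cite{V1} gave an exponential bound for all $k$, which Martin made linear.

\begin{theorem}[Martin \cite{Ma}]\label{martin}
For $k\geq3$ one has $\G(k)\leq 2k-2$.
\end{theorem}

Colombo, Martin, Naranjo and Pirola \cite{CMNP} extended this to orbits of higher dimension. The published bounds that we know of are all linear at best; see \cite{CM} for a survey. Martin proposed the following improvement.

\begin{conjecture}[Martin, \S5.3 of \cite{Ma}]\label{conj}
For all $k$ one has $\G(k)\leq k+1$.
\end{conjecture}

In this paper we treat Theorem \ref{martin} as the first case of a statement about supports. For a closed subset $X$ of an abelian $g$-fold $A$, set
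$$\Sigma_k(X):=\Big\{a_1\in A:\ \sum_{i=1}^k m_i\{a_i\}\in \operatorname{Im}\big(CH_0(X)\to CH_0(A)\big)\text{ for some }a_2,\dots,a_k\in A,\ m_i\in\Z_{>0}\Big\}.$$
This is a countable union of closed subsets, and it contains $X$. For $1\leq e\leq g$, let
$$\K_e(A):=\inf\{k:\ \dim X<e\leq\dim\Sigma_k(X)\text{ for some closed }X\subset A\}.$$
This is the number of points needed before rational equivalence can push a family of effective cycles that sweeps out dimension $e$ into smaller dimension. Taking for $X$ the support of a cycle, we see that orbits of degree less than $\K_1(A)$ are countable.

For $e\geq2$ the question is no longer about orbits: the classes may vary continuously, and the cycles on $X$ may have any number of points. If $C$ is a curve generating $A$, the inclusion $\Sigma_k(X)+C\subset\Sigma_k(X+C)$ gives $\K_{e+1}(A)\leq\K_e(A)$. A lower bound for $\K_e(A)$ therefore becomes stronger as $e$ grows. Our main result is the following.

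\begin{thmA}
Let $A$ be a very general abelian variety of dimension $g$. For all integers $e\geq1$ and $2e\leq w\leq g$,
$$\K_e(A)\geq 2+(w-e)\left\lfloor\frac1w\binom{g-w+1}{2}\right\rfloor .$$
\end{thmA}

The choice $w=2e$ gives $\K_e(A)>(g-2e)^2/4-e$. When $e=o(g)$, a choice of $w$ near $\sqrt{eg}$ gives $\K_e(A)\geq(\frac12-o(1))g^2$. The case $e=1$ already improves Theorem \ref{martin}.

\begin{corA}
One has $\G(k)\leq\sqrt{2k}+O(k^{1/4})$, and Conjecture \ref{conj} holds.
\end{corA}

The hypothesis $2e\leq g$ is essential. Above the middle dimension the threshold is linear, and we determine it up to an error of $\sqrt{2g}$.

\begin{thmB}
If $A$ is a very general abelian variety of dimension $g$ and $g/2<e\leq g$, then
$$g-e+2-\sqrt{2g}\leq\K_e(A)\leq g-e+2 .$$
\end{thmB}

Theorem \ref{martin} implies that $\Sym^kA$ contains no rational curve when $k$ is small. This consequence also extends to higher dimension, in the spirit of Ein's theorem on very general hypersurfaces \cite{E}.

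\begin{thmC}
Let $A$ be a very general abelian variety of dimension $g\geq3$, and let $2k-1\leq\binom{g-2}{2}$. If $Y\subset\Sym^kA$ is an irreducible subvariety and $Z\subset A^k$ is a component of its preimage, then
$$\kappa(Y)=\kappa(Z)=\dim Z-\dim\operatorname{Stab}(Z).$$
In particular, $Y$ is of general type if $\dim Y<g$.
\end{thmC}

Let us describe the proof of Theorem \ref{main} and the origin of its ingredients. The method of \cite{P,AP,V1,Ma} specializes $A$ to a variety isogenous to $B\times B'$, projects to $B$, and lets $B'$ vary. We use instead the analytic loci on which $w$ arbitrary holomorphic one-forms have constant periods. These pass through very general points of moduli. Along them, Mumford's argument gives a linear relation among $k$ determinants of size $w$, one for each point of the cycle.

Gao's Ax--Schanuel theorem \cite{G} allows us to prescribe $w-e$ columns of these determinants at many points. This step is modeled on the study of the rank of the Betti map in \cite{ACZ,G}. A theorem of Ax--Schanuel type was also used by Voisin \cite{V2} to show that a divisor of square zero on a very general abelian variety of dimension at least $4$ is torsion. We then choose the columns by a matroid partition argument, similar to the one used by Nagel and Trok \cite{NT} for the regularity of fat points. The relation becomes a vanishing sum of squares. This last step generalizes the Gram determinant computation in \S2.3 of \cite{Ma}.

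Section \ref{prelim} contains the form of Mumford's theorem that we need. Section \ref{leaves} introduces the loci above and applies Ax--Schanuel. Theorem \ref{main} is proved in Section \ref{separating}. In Section \ref{further} we prove Theorems \ref{large} and \ref{kodaira} and state what remains open.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We work over $\C$, and $CH_0$ has rational coefficients. Fix a polarization type $\Delta=\operatorname{diag}(d_1,\dots,d_g)$ and a level at least $3$. Let $\cA\to\cM$ be the universal family over a component of the corresponding moduli space, and put
$$n:=\dim\cM=\binom{g+1}{2},\qquad n_w:=\binom{g-w+1}{2}.$$
We call $A$ \emph{very general} if its moduli point lies on no proper subvariety of $\cM$ defined over $\overline\Q$.

The letter $S$ denotes an irreducible variety \'etale over $\cM$, and $\cY\to S$ denotes a smooth morphism with $\cY$ irreducible. Vectors tangent to its fibers are called \emph{vertical}. We write $\cA(\cY)$ for the group of $\cM$-morphisms $\cY\to\cA$. If $L\subset S$ is a locally closed analytic submanifold, $\cA_L$ and $\cY_L$ are the families restricted to $L$.

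\begin{remark}\label{spread}
Any finite collection of varieties and morphisms attached to a very general $A$ is a fiber of a family over some $S$, whose very general fibers are conjugate to it under $\operatorname{Aut}(\C)$. Indeed, the collection is the fiber at a $\overline\Q$-generic point of a family over a $\overline\Q$-variety dominating $\cM$. Take for $S$ a slice through that point which is \'etale over $\cM$. We shrink $S$ freely.
\end{remark}

\subsection{Mumford's theorem in families}

\begin{proposition}\label{mumford}
Let $A$ be very general, and suppose that $\dim X<e\leq\dim\Sigma_k(X)$ for a closed subset $X\subset A$. Then there are $\cY\to S$, elements $x_1,\dots,x_k\in\cA(\cY)$ and positive integers $m_1,\dots,m_k$ with the following properties.
\begin{enumerate}
\item At some point of $\cY$, the map $dx_1$ has rank at least $e$ on vertical vectors.
\item For every submanifold $L\subset S$ and every holomorphic form $\Omega$ on $\cA_L$, the contraction of $\sum_i m_i\,x_i^*\Omega$ with any $e$ vertical vectors of $\cY_L$ is zero.
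\end{enumerate}
\end{proposition}

\begin{proof}
Fix $l$ and integers $m_i>0$ and $m_j'$. The tuples $(a,b)\in A^k\times X^l$ for which $\sum m_i\{a_i\}-\sum m_j'\{b_j\}$ is rationally equivalent to zero form a countable union of closed subsets \cite{R}. As the integers vary, their first projections cover $\Sigma_k(X)$. We therefore find a smooth irreducible variety $Y$ and morphisms $x_i:Y\to A$ and $x_j':Y\to X$ such that $\dim x_1(Y)\geq e$ and
$$z:=\sum m_i\{x_i\}-\sum m_j'\{x_j'\}$$
is rationally trivial at every point of $Y$. It is then trivial at the geometric generic point.

After replacing $Y$ by a variety \'etale over it, we may write $z$ as a finite sum of cycles $f_*(\varphi^*\{0\}-\varphi^*\{\infty\})$. Here $\mathcal C\to Y$ is a smooth projective family of curves, $f:\mathcal C\to A$ is a morphism, and $\varphi:\mathcal C\to Y\times\mathbb P^1$ is finite. We may also assume that $\varphi^*\{0\}$ and $\varphi^*\{\infty\}$ are sums of disjoint sections with multiplicities. Spread all of this out by Remark \ref{spread}, keeping the same letters for the maps. Then (1) holds.

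The trace $\varphi_*f^*\Omega$ is a holomorphic form on $\cY_L\times\mathbb P^1$, so it is pulled back from $\cY_L$. If $\varphi^*\{0\}=\sum\nu_\sigma\sigma$, then $\varphi$ has the local form $(y,t)\mapsto(y,t^{\nu_\sigma})$ near the section $\sigma$. The trace therefore restricts to $\sum\nu_\sigma(f\circ\sigma)^*\Omega$ on $\cY_L\times\{0\}$, and similarly at $\infty$. These two restrictions agree, and so
$$\sum m_i\,x_i^*\Omega=\sum m_j'\,x_j'^*\Omega .$$
Each $dx_j'$ has rank less than $e$ on vertical vectors, which gives (2).
\end{proof}

\section{Leaves and projection}\label{leaves}

\subsection{Setup}
Fix $\cY\to S$, and identify a small ball $U\subset S$ with an open subset of the Siegel space $\mathbb H_g$, so that
$$\cA_\tau=\C^g/(\tau\Z^g+\Delta\Z^g),\qquad\tau\in U.$$
Let $\xi$ be a complex $w\times g$ matrix of rank $w$. We call the fibers of $\tau\mapsto\xi\tau$ in $U$ \emph{leaves}. They are open subsets of affine spaces of dimension $n_w$. Along a leaf $L$ the periods of $\xi\,dz$ are constant. Hence
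$$\alpha=(\alpha_1,\dots,\alpha_w):=\xi\,dz$$
is a well-defined $\C^w$-valued holomorphic one-form on the total space $\cA_L$. It plays the role of the differential of a projection to a fixed factor of dimension $w$.

Put $V:=\cA(\cY)\otimes\Q$. For $y\in\cY_U$, let $L$ be the leaf through its image and let $T_y$ be the tangent space to $\cY_L$ at $y$. Since $x^*\alpha$ is additive in $x\in\cA(\cY)$, we obtain a $\Q$-linear map
$$\partial_y:V\to\operatorname{Hom}_\C(T_y,\C^w),\qquad \partial_yx:=(x^*\alpha)_y .$$

\subsection{Independence along leaves}
Let $\mathbf u:\C^{gr}\times\mathbb H_g\to\cA^r$ be the uniformization of the $r$-th fiber power of $\cA$ over $\cM$. The following is the case we need of Theorem 1.1 of \cite{G}, which is proved there for every mixed Shimura variety of Kuga type.

\begin{theorem}[Gao]\label{AS}
Let $N\subset\C^{gr}\times\mathbb H_g$ be a connected, locally closed analytic submanifold. Let $H$ be the smallest weakly special subvariety of $\cA^r$ containing $\mathbf u(N)$. Then
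$$\dim N^{\mathrm{Zar}}+\dim\mathbf u(N)^{\mathrm{Zar}}\geq\dim N+\dim H .$$
\end{theorem}

We recall from \cite{G} the shape of such an $H$. It lies over a weakly special subvariety of $\cM$. After a finite base change, it is a translate of an abelian subscheme by a torsion section and a constant section of the isotrivial part.

Suppose that $H$ has positive dimensional image in $\cM$ and contains a point $(a_1,\dots,a_r)$ of a very general fiber, with the $a_i$ linearly independent over $\Z$. Then $H=\cA^r$. Indeed, $\mathrm{PSp}_{2g}$ is simple, so a positive dimensional weakly special subvariety through a Hodge generic point is all of $\cM$. Over $\cM$ there is no isotrivial part, and the geometric generic endomorphism ring is $\Z$. A proper $H$ would thus satisfy a nontrivial equation $\sum c_ia_i=0$ with $c_i\in\Z$.

\begin{proposition}\label{indep}
Let $x_1,\dots,x_r\in V$ be linearly independent, and let $\lambda:(\C^w)^r\to\C^c$ be a linear surjection with $c\leq n_w$. Then
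$$\lambda\circ(\partial_yx_1,\dots,\partial_yx_r):T_y\to\C^c$$
is surjective for $y$ in a dense open subset of $\cY_U$, in the Euclidean topology.
\end{proposition}

\begin{proof}
Openness is clear, and we may assume that $x_i\in\cA(\cY)$. At a very general point of $\cY$ the values of the $x_i$ are independent over $\Z$. Through such a point passes a subvariety \'etale over $S$, on which the $x_i$ remain independent. It suffices to treat this subvariety, so we assume that $\cY=S$.

Suppose that surjectivity fails on a nonempty open set $O\subset U$. Shrinking $O$, lift $x_i$ to a holomorphic map $z_i:O\to\C^g$, and assume that
$$F:\tau\mapsto\big(\xi\tau,\ \lambda(\xi z_1(\tau),\dots,\xi z_r(\tau))\big)$$
has constant rank. The fibers of $F$ then have dimension greater than $n_w-c\geq0$. Take a connected component of a fiber through a very general point, and embed it as $N\subset\C^{gr}\times\mathbb H_g$ by $(z_1,\dots,z_r,\tau)$. By the discussion above, $H=\cA^r$, which has dimension $n+gr$.

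The manifold $N$ lies in an affine subspace of dimension $n_w+gr-c$. Its image $\mathbf u(N)$ lies in the image of $S$ in $\cA^r$, which has dimension $n$. Theorem \ref{AS} gives
$$(n_w+gr-c)+n\geq\dim N+n+gr .$$
Thus $\dim N\leq n_w-c$, a contradiction.
\end{proof}

\section{Separating points and a proof of the main theorem}\label{separating}

\subsection{Separating points}
The two previous sections reduce our problem to linear algebra. Below, affine maps and affine independence are understood over $\Q$.

\begin{proposition}\label{relation}
Keep the hypotheses of Proposition \ref{mumford}. Let $e\leq w\leq g$, and put $u:=w-e$ and $\rho:=\lfloor n_w/w\rfloor$. There are points $x_1,\dots,x_k$ of a $\Q$-vector space $V$, positive integers $m_i$, a space $P$ of affine maps $V\to\C^w$, and a map $\pi:V\to\bigwedge^e\C^w$, with the following properties.
\begin{enumerate}
\item[(a)] The map $\pi$ is a wedge product of $e$ linear maps $V\to\C^w$, and $\pi(x_1)\neq0$.
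\item[(b)] Elements of $P$ take arbitrary values on any affinely independent set of at most $\rho+1$ of the points $x_i$.
\item[(c)] For all $p_1,\dots,p_u\in P$,
\begin{equation}\label{det}
\sum_{i=1}^k m_i\,\pi(x_i)\wedge p_1(x_i)\wedge\dots\wedge p_u(x_i)=0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\cY$, $x_i$ and $m_i$ from Proposition \ref{mumford}, and let $V=\cA(\cY)\otimes\Q$. Since $w\geq e$, we can choose $U$ and $\xi$ so that $\partial_yx_1$ has rank at least $e$ on vertical vectors, for $y$ in a nonempty open subset of $\cY_U$.

For each affinely independent set $\{x_{i_0},\dots,x_{i_r}\}$ with $r\leq\rho$, apply Proposition \ref{indep} to the differences $x_{i_j}-x_{i_0}$, with $\lambda$ the identity. There are finitely many such sets, so our open subset contains a point $y$ at which all the resulting maps are surjective. Choose vertical vectors $v_1,\dots,v_e$ at $y$ whose images under $\partial_yx_1$ are independent, and set
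$$\pi(x):=\partial_yx(v_1)\wedge\dots\wedge\partial_yx(v_e),\qquad P:=\{x\mapsto\partial_yx(t)+b:\ t\in T_y,\ b\in\C^w\}.$$
Then (a) and (b) hold.

For (c), write $p_a(x)=\partial_yx(t_a)+b_a$ and expand \eqref{det} by multilinearity. Consider the term in which $t_a$ is used for $a\in J$ and $b_a$ for $a\notin J$. Contracting the determinant of $\C^w$ with these $b_a$ gives a constant alternating form. Evaluating it on $\alpha$ gives a holomorphic form $\Omega$ on $\cA_L$. Up to sign, our term is the value of $\sum m_ix_i^*\Omega$ on $v_1,\dots,v_e$ and $(t_a)_{a\in J}$. It vanishes by Proposition \ref{mumford}(2).
\end{proof}

The $x_i$ may satisfy many affine relations, and then (b) does not let us isolate a single term of \eqref{det}. We isolate instead the terms in a small affine subspace. We use the Rado--Horn theorem \cite{H,Ra}: a finite family of vectors can be partitioned into $u$ linearly independent subfamilies if every subfamily $J$ spans a space of dimension at least $|J|/u$.

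\begin{lemma}\label{partition}
Let $x_1,\dots,x_k$ be points of $V$, not necessarily distinct. Suppose that $k\leq1+u\rho$ for integers $u\geq1$ and $\rho\geq0$. Then there are an affine subspace $E\ni x_1$, spanned by some of the $x_i$, and a partition
$$\{i:x_i\notin E\}=I_1\sqcup\dots\sqcup I_u$$
into possibly empty sets, with the following property. For each $a$, the affine span of $E$ and $(x_i)_{i\in I_a}$ has dimension $\dim E+|I_a|$, and this number is at most $\rho$.
\end{lemma}

\begin{proof}
Translate so that $x_1=0$. For a linear subspace $E$ spanned by some of the points, let $N(E):=\#\{i:x_i\in E\}$. Choose $E$ maximizing $N(E)-u\dim E$. Comparison with the zero subspace gives $N(E)\geq1+u\dim E$.

Let $J$ be a set of indices with $x_i\notin E$, and let $E'$ be the span of $E$ and the corresponding points. By maximality,
$$|J|\leq N(E')-N(E)\leq u\dim(E'/E).$$
The Rado--Horn theorem gives a partition into sets $I_1,\dots,I_u$ that are independent in $V/E$.

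If $|I_a|>|I_b|+1$, some element of $I_a$ lies outside the span of $I_b$ in $V/E$, and we move it to $I_b$. This lowers $\sum|I_a|^2$, so we may assume that the sizes differ by at most one. Their sum is $k-N(E)\leq u(\rho-\dim E)$. Hence $|I_a|\leq\rho-\dim E$ for all $a$.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{main}
Let $A$ be a very general abelian variety of dimension $g$. For all integers $e\geq1$ and $2e\leq w\leq g$,
$$\K_e(A)\geq 2+(w-e)\left\lfloor\frac1w\binom{g-w+1}{2}\right\rfloor .$$
\end{theorem}

\begin{proof}
Otherwise Proposition \ref{relation} applies with $k\leq1+u\rho$, where $u=w-e\geq e$. Take $E$ and $I_1,\dots,I_u$ from Lemma \ref{partition}.

Let $\ell_1,\dots,\ell_u:E\to\C$ be affine functions, and let $b_1,\dots,b_u\in\C^w$. Choose an affine basis of $E$ among the $x_i$. Together with $(x_i)_{i\in I_a}$, it forms an affinely independent set of at most $\rho+1$ points. By (b), there is a map $p_a\in P$ that equals $\ell_ab_a$ on $E$ and vanishes at $x_i$ for $i\in I_a$. With this choice every term of \eqref{det} with $x_i\notin E$ vanishes, and we are left with
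$$\Big(\sum_{i:\,x_i\in E}m_i\,\ell_1(x_i)\cdots\ell_u(x_i)\,\pi(x_i)\Big)\wedge b_1\wedge\dots\wedge b_u=0 .$$
The pairing between $\bigwedge^e\C^w$ and $\bigwedge^u\C^w$ is perfect, and the $\ell_a$ and $b_a$ are arbitrary. Hence
\begin{equation}\label{moments}
\sum_{i:\,x_i\in E}m_i\,f(x_i)\,\pi(x_i)=0
\end{equation}
for every polynomial $f$ on $E$ of degree at most $u$ with complex coefficients.

By (a), some coordinate $h$ of $\pi$ satisfies $h(x_1)\neq0$, and $h|_E$ is a polynomial of degree at most $e\leq u$. Since $E$ is an affine space over $\Q$, the complex conjugate $\overline h$ is also such a polynomial. Taking $f=\overline h$ in \eqref{moments} gives
$$\sum_{i:\,x_i\in E}m_i\,|h(x_i)|^2=0 .$$
This is impossible, because $x_1\in E$ and all $m_i$ are positive.
\end{proof}

\begin{corollary}\label{orbits}
One has $\G(k)\leq\sqrt{2k}+O(k^{1/4})$, and Conjecture \ref{conj} holds.
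\end{corollary}

\begin{proof}
Orbits of degree less than $\K_1(A)$ are countable. The choice $w=\lceil\sqrt g\,\rceil$ gives $\K_1(A)\geq g^2/2-O(g^{3/2})$, which proves the first claim. The choice $w=2$ gives
\begin{equation}\label{two}
\K_1(A)\geq2+\left\lfloor\frac{(g-1)(g-2)}4\right\rfloor,
\end{equation}
and this is at least $g$ when $g\geq5$. The remaining cases $k<g\leq4$ of the conjecture are the trivial case $k=1$ and the theorems of \cite{P} and \cite{AP}.
\end{proof}

\begin{remark}
For $g=100$, the choice $w=7$ shows that orbits of degree at most $3745$ are countable, where Theorem \ref{martin} reaches degree $51$.

Inequality \eqref{two} also proves Conjecture 6.2 of \cite{V1} for $g\geq6$. That conjecture asserts that the cycles of degree $k$ with sum $0_A$ and positive dimensional orbit sweep out a subset of $A$ of dimension at most $k-1$. The subset is empty for $k\leq g$, and there is nothing to prove for $k>g$.
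\end{remark}

\section{Further observations and results}\label{further}

\subsection{Existence results above the middle dimension}
When $2e>g$, we no longer have enough columns to take $f=\overline h$ in \eqref{moments}. In this range there are indeed examples with few points, on every abelian variety.

\begin{theorem}\label{large}
If $A$ is a very general abelian variety of dimension $g$ and $g/2<e\leq g$, then
$$g-e+2-\sqrt{2g}\leq\K_e(A)\leq g-e+2 .$$
\end{theorem}

\begin{proof}
We start with the upper bound. The set $\{0,\dots,g+1\}$ contains $\lfloor g/2\rfloor+1\leq e$ odd integers. Choose a subset $J$ with $e$ elements that contains all of them. Let $C\subset A$ be an irreducible curve generating $A$. For $(c_j)\in C^J$, put
$$a_i:=\sum_{j\in J}(i-j)c_j\in A,\qquad 0\leq i\leq g+1 .$$
These points form an arithmetic progression. By Bloch's theorem \cite{B}, the Pontryagin product of $g+1$ zero-cycles of degree zero vanishes in $CH_0(A)$. Hence
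$$\sum_{i=0}^{g+1}(-1)^i\binom{g+1}{i}\{a_i\}=\{a_0\}*\big(\{0_A\}-\{a_1-a_0\}\big)^{*(g+1)}=0 .$$
For $i\in J$, the point $a_i$ does not depend on $c_i$. These points therefore stay in a fixed closed subset $X$ of dimension at most $e-1$. Every $i\notin J$ is even, so the effective cycle $\sum_{i\notin J}\binom{g+1}{i}\{a_i\}$ is equivalent to a cycle on $X$. It has $g+2-e$ terms. Each of its points sweeps out a subvariety of dimension $e$, because the tangent lines at $e$ general points of $C$ are independent. Thus $\dim\Sigma_{g+2-e}(X)\geq e$.

For the lower bound, let $j:=\lfloor\sqrt{2g}\rfloor$ and $w:=g-j$. It suffices to show that $\K_e(A)\geq w-e+2$, and we may assume that $w\geq e$. From $j^2+2j\geq2g$ we get $n_w=j(j+1)/2\geq w$, so that $\rho\geq1$.

Suppose that Proposition \ref{relation} applies with $k\leq u+1$, and let $b_1,\dots,b_u\in\C^w$. At most $u$ of the $x_i$ differ from $x_1$ in $V$. By (b), we can choose $p_1,\dots,p_u\in P$ with $p_a(x_1)=b_a$, in such a way that each of these $x_i$ is a zero of some $p_a$. Then \eqref{det} reads
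$$\Big(\sum_{i:\,x_i=x_1}m_i\Big)\,\pi(x_1)\wedge b_1\wedge\dots\wedge b_u=0 .$$
Since the $b_a$ are arbitrary, this contradicts (a).
\end{proof}

\subsection{Subvarieties of symmetric powers}
We now combine Proposition \ref{indep} with the local computation underlying the Reid--Tai criterion \cite{T}.

\begin{theorem}\label{kodaira}
Let $A$ be a very general abelian variety of dimension $g\geq3$, and let $2k-1\leq\binom{g-2}{2}$. If $Y\subset\Sym^kA$ is an irreducible subvariety and $Z\subset A^k$ is a component of its preimage, then
$$\kappa(Y)=\kappa(Z)=\dim Z-\dim\operatorname{Stab}(Z).$$
In particular, $Y$ is of general type if $\dim Y<g$.
\end{theorem}

\begin{proof}
The second equality is Ueno's theorem \cite[Theorem 10.9]{U}. The last assertion follows from the two equalities, since $A$ is simple. As $\kappa(Y)\leq\kappa(Z)$, it remains to prove the opposite inequality.

Let $Y'$ be a smooth projective model of $Y$, and let $q:Z'\to Y'$ be its normalization in $\C(Z)$. This is a Galois cover. Its group $G$ permutes the coordinate maps $x_1,\dots,x_k$ to $A$, which are regular on the smooth locus $Z^\circ$ of $Z'$. Write
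$$K_{Z'}=q^*K_{Y'}+R,\qquad R=\sum_D(\nu_D-1)D,\qquad\nu_D\geq2 .$$
We claim that $q^*K_{Y'}-D_0$ is linearly equivalent to an effective divisor for each component $D_0$ of $R$. The same then holds for $Nq^*K_{Y'}-K_{Z'}$, where $N=1+\sum(\nu_D-1)$. Hence
$$\kappa(Y)=\kappa(Z',q^*K_{Y'})\geq\kappa(Z',K_{Z'})\geq\kappa(Z).$$

To prove the claim, spread out $Z^\circ$ with all these data to a family $\cY\to S$. By Remark \ref{spread}, it suffices to treat a very general fiber. Take $w=3$ and any $\xi$. Let $M\subset V$ be the span of the differences $x_i-x_j$. It is a representation of $G$ over $\Q$, of dimension $r\leq k-1$. By linearity, each $x\in M\otimes\C$ defines one-forms $x^*\alpha_1,x^*\alpha_2,x^*\alpha_3$ on every $\cY_L$. Put
$$\Theta:=\bigwedge_x x^*\alpha_1\wedge x^*\alpha_2,$$
where $x$ runs over a basis of $M\otimes\C$. Up to a nonzero scalar, $\Theta$ does not depend on the basis.

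Let $\gamma$ generate the inertia group of a component $D$ of $R$. It acts nontrivially on $M$. Otherwise, since it fixes $\sum x_i$, each $x_i\circ\gamma-x_i$ would be a torsion section. This section vanishes along $D$, so it would be zero, and $\gamma$ would be trivial.

Near a general point of $D$, choose relative coordinates in which $D=\{t=0\}$, such that $\gamma$ multiplies $t$ by a primitive $\nu_D$-th root of unity $\zeta$ and fixes the other coordinates. If $\gamma^*x=\zeta^jx$ with $0\leq j<\nu_D$, then each $x^*\alpha_b$ lies in $t^j\Omega^1(\log D)$. The determinant of $\gamma$ on $M$ is $\pm1$, so twice the sum of the exponents $j$ over an eigenbasis is a positive multiple of $\nu_D$. Thus, for every $D$,
$$\Theta\in t^{\nu_D}\,\Omega^{2r}(\log D).$$

Now choose an eigenvector $x_0\in M\otimes\C$ on which the inertia group of $D_0$ acts nontrivially. The form $\Theta':=\Theta\wedge x_0^*\alpha_3$ satisfies the same conditions, with one more factor $t$ along $D_0$. Since $2r+1\leq n_3$, Proposition \ref{indep} shows that $\Theta'$ is nonzero at some point of a very general fiber, which we again call $Z^\circ$.

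Along this fiber, expand $\Theta'=\sum_I d\tau_I\wedge\sigma_I$. Here the $d\tau_I$ are wedge products of differentials of coordinates on $L$, and the $\sigma_I$ are local forms on $Z^\circ$. Choose $I$ of least cardinality with $\sigma_I\neq0$. Then $\sigma_I$ does not depend on the choice of relative coordinates, so it is a global holomorphic form on $Z^\circ$. It satisfies the same vanishing conditions as $\Theta'$.

The map $Z^\circ\to A^k$ is generically an immersion. The product of $\sigma_I$ with a suitable translation invariant form is therefore a nonzero canonical form. It vanishes to order at least $\nu_D-1$ along each $D$, and at least $\nu_{D_0}$ along $D_0$. This proves the claim.
\end{proof}

\subsection{Further questions}
We have not determined the order of growth of $\K_e(A)$ for $e\leq g/2$. The bound of Theorem \ref{main} is limited by the number of moduli, and we do not know whether $\K_1(A)$, or the gonality of $A$, grows faster than $g^2$. Our estimates also do not describe the passage from quadratic to linear behavior as $e$ approaches $g/2$ from below. Finally, we do not know whether the term $\sqrt{2g}$ in Theorem \ref{large} is needed.

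\end{document}
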